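# Segal's theorem for smooth hypersurfaces in linearly many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{N-1}$ be any smooth complex hypersurface of degree $d$, and let $C$ be a compact Riemann surface. If $N>9(d-1)$, we prove that the holomorphic maps $C\to X$ of degree $e$ approximate the continuous maps, in homotopy and integral homology, through a range growing linearly with $e$. This is the Cohen–Jones–Segal conjecture for these hypersurfaces, in its unbased form and in every genus. If $N>6(d-1)$, we prove that the space of rational curves of each degree on $X$ is irreducible of the expected dimension. The best previous threshold for the underlying circle method was quadratic in $d$.

## 1. Introduction

Throughout, $X=\{Q=0\}\subset \mathbb P^{N-1}$ is a smooth complex hypersurface of degree $d\ge2$, and $C$ is a compact Riemann surface of genus $g$ with canonical bundle $K$. Put
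$$\delta=d-1,\qquad \kappa=\frac{2N}{3\delta}.$$
Let $\mathrm{Hol}_e(C,X)\subset \mathrm{Map}_e(C,X)$ be the spaces of holomorphic and continuous maps $f$ with $\deg f^*\mathcal O(1)=e$.

**Theorem A.** *Suppose $N>9(d-1)$. There is a constant $c=c(N,d,g)$ such that the inclusion $\mathrm{Hol}_e(C,X)\to\mathrm{Map}_e(C,X)$ induces isomorphisms on homotopy groups and on integral homology in all degrees*
$$i\le \Big(\frac{N}{3(d-1)}-3\Big)e-c.$$

**Theorem B.** *Suppose $N>6(d-1)$ and $e\ge 2g+1+5Ng/(\kappa-4)$. Then the scheme $\mathrm{Hol}_e(C,X)$ is an irreducible local complete intersection of the expected dimension $(N-d)e+(N-2)(1-g)$. For $C=\mathbb P^1$ this covers every $e\ge1$.*

Neither theorem assumes that $X$ is general. We do not claim that the constants $9$ and $6$ are optimal, and we do not treat based maps or positive characteristic.

### Previous results

*Topology.* Segal [Se] compared holomorphic and continuous maps to projective space. The expectation that his theorem extends to Fano targets is known as the Cohen–Jones–Segal conjecture [CJS]; see the survey [Ta]. Versions are known for flag manifolds, including quadrics [BHMM], for toric varieties [Gu], for certain blowups [DT], and for quartic del Pezzo surfaces [DLTT].

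For affine hypersurfaces with $N>2^d(d-1)$, Browning and Sawin [BS1] computed the first page of a spectral sequence for the compactly supported cohomology. They left the comparison with continuous maps as a conjecture. To my knowledge, no Segal-type theorem was known for a smooth projective hypersurface of degree and dimension at least $3$.

*Irreducibility.* For rational curves on a general hypersurface there are nearly optimal results [RY], and cubics are treated in [CS]. For arbitrary smooth hypersurfaces the known results are as follows.

- The circle method gives irreducibility when $N$ is exponential in $d$ [BV, BS2, H1, Bu].
- Beheshti and Riedl [BR] treat rational curves when $N\ge(e+1)(d-1)+2$, a bound that grows with $e$.
- Hase-Liu [H2] recently lowered the threshold for the circle method over $\mathbb F_q(t)$, for $q$ large, to $N>2d(d-1)$.

A linear threshold was known for Fermat hypersurfaces, by work of Sawin [Sa].

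### The method

We start from the idea behind Tian and Xu's treatment [TX] of Witten's gauged linear sigma model [Wi] in the geometric phase. One studies curves in $X$ using fields valued in a *linear* space, and imposes the equation through the Lagrange multiplier superpotential $W=p\,Q(x)$. Control comes from the homogeneity of $W$ and from its Morse–Bott property, which amounts to the smoothness of $X$. We apply this idea to the topology of the moduli space. No theorem of [TX] is needed.

Let $L$ be a line bundle on $C$ of degree $e\ge 2g+1$. Set
$$V=H^0(L)^N,\qquad H=H^0(L^d),\qquad v=\dim V,\qquad h=\dim H.$$
Our multiplier is a class $\alpha\in H^1(K\otimes L^{-d})=H^*$, and the superpotential on $V$ is
$$W_\alpha(x)=\alpha(Q(x)).$$
An effective divisor $D$ *supports* $\alpha$ if $\alpha$ vanishes on $H^0(L^d(-D))$. Let $m(\alpha)$ be the least degree of a supporting divisor, and let $r(\alpha)$ be the codimension of $\operatorname{Crit}W_\alpha$ in $V$.

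**Theorem C.** *For every $\alpha\in H^*$, we have $r(\alpha)\ge\kappa\, m(\alpha)-5Ng$.*

For $g=0$, Hase-Liu [H2] proved $r(\alpha)\ge N\big(\lfloor\min(m(\alpha),e+1)/\delta\rfloor-1\big)$. That bound stops growing at $m(\alpha)=e+1$, whereas $m(\alpha)$ can be about $de/2$. Theorem C keeps growing, and this is what makes the number of variables linear.

The use of these critical loci is due to Pugin and Sawin (see [Sa]), and Section 4 is a topological form of the geometric circle method of [BS1]. There are two new steps. The first is the proof of Theorem C, which combines a slope argument in the spirit of Bost [Bo] with a count of leading monomials as in Okounkov [Ok]. The second is a closed embedding of Vassiliev's resolution of a discriminant [Va] into the set $\{\operatorname{Re}W\ge0\}$. This links the circle method to continuous maps without computing any differentials.

## 2. Supporting divisors

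Write $Q_i=\partial Q/\partial x_i$. Since $X$ is smooth, the $Q_i$ have no common zero except $0$. The next lemma is standard; compare [H1, Sa].

**Lemma 2.1.**

1. *For every $\alpha$, we have $m(\alpha)\le de/2+1$.*
2. *The set $\{\alpha: m(\alpha)\le m\}$ is Zariski closed of dimension at most $2m$.*
3. *Suppose $m(\alpha)\le e-2g$. There is a unique supporting divisor $D_\alpha$ of degree $m(\alpha)$. It is contained in every supporting divisor of degree at most $e-2g$, and it varies continuously on each level set of $m$.*
4. *In the situation of (3), $\operatorname{Crit}W_\alpha$ consists of the $x$ vanishing on $\lceil D_\alpha/\delta\rceil$. In particular $r(\alpha)\ge Nm(\alpha)/\delta$.*

*Proof.* (1) Take a line bundle $M$ of degree $\lfloor de/2\rfloor+1$. By Riemann–Roch, $h^0(M)>h^0(L^dM^{-1})$. So some nonzero $\sigma\in H^0(M)$ satisfies $\alpha(\sigma H^0(L^dM^{-1}))=0$, and its divisor supports $\alpha$.

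(2) We may assume $m\le de/2+1$. Then $H^1(L^d(-D))=0$ for $D\in\mathrm{Sym}^mC$. The functionals supported by $D$ therefore form a rank $m$ subbundle of $\mathrm{Sym}^mC\times H^*$. Our set is its image under the proper projection to $H^*$.

(3) If $D_1,D_2$ have degree at most $e-2g$, then $H^1(L^d(-\operatorname{lcm}(D_1,D_2)))=0$. Hence
$$H^0(L^d(-D_1))+H^0(L^d(-D_2))=H^0(L^d(-\gcd(D_1,D_2))).$$
So if both divisors support $\alpha$, their gcd does too. The map $\alpha\mapsto D_\alpha$ is continuous because its graph is closed and its target is compact.

(4) The functional $\alpha$ is a linear combination of Taylor coefficients along $D_\alpha$. By minimality, the top coefficient at each point occurs. Since $H^0(L)\to H^0(L|_{D_\alpha})$ is onto, $x$ is critical exactly when every $Q_i(x)$ vanishes on $D_\alpha$. Finally, $\min_i\operatorname{ord}_pQ_i(x)=\delta\min_i\operatorname{ord}_px_i$. ∎

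## 3. Proof of Theorem C

Fix $\alpha$, and put $m=m(\alpha)$ and $e'=e-(m-g)/\delta$. We use the fact that in characteristic zero, tensor products and symmetric powers of semistable bundles are semistable [HuL, Chapter 3].

### Step 1. Lifting the gradient

The class $\alpha$ defines an extension
$$0\to K\to E\xrightarrow{\ \pi\ }L^d\to0.$$
A line subbundle of $E$ other than $K$ maps isomorphically onto some $L^d(-D)$. Then $D$ supports $\alpha$, so this subbundle has degree at most $de-m$. Also $\deg K\le\mu(E)=de/2+g-1\le de-m+g$, by Lemma 2.1(1). Therefore
$$\mu_{\max}(EL^{-1})\le\delta e'.\tag{3.1}$$

The connecting map $H^0(L^\delta)\to H^1(KL^{-1})=H^0(L)^*$ sends $f$ to $\pm\alpha(f\,\cdot)$. Thus $x$ is critical exactly when each $Q_i(x)$ lifts to a section $c_i(x)\in H^0(EL^{-1})$. The lift is unique, because $H^0(KL^{-1})=0$. It depends linearly on $Q_i(x)$, so $c_i$ is a homogeneous polynomial map of degree $\delta$ on $\operatorname{Crit}W_\alpha$.

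Fix an effective divisor $D_0$ of degree $2g$. Let $S$ be a reduced irreducible component of maximal dimension of $\operatorname{Crit}W_\alpha\cap H^0(L(-D_0))^N$. These sets are cones, so
$$\dim S\ge\dim\operatorname{Crit}W_\alpha-2gN.\tag{3.2}$$

### Step 2. A graded algebra over the function field

Let $R=\mathbb C[S]$, a graded domain, and let $\Bbbk=\mathbb C(C)$. A finite-dimensional $\Bbbk$-subspace $M\subset R\otimes\Bbbk$ is the generic fibre of a unique saturated subsheaf of $R\otimes\mathcal O_C$. This subsheaf is a vector bundle, and we write $\deg M$ for its degree.

Regard $x_i$ and $c_i$ as sheaf maps
$$L^{-1}\to R_1\otimes\mathcal O_C,\qquad E^*L\to R_\delta\otimes\mathcal O_C.$$
After choosing rational frames, each $x_i$ is an element of $R_1\otimes\Bbbk$, and each $c_i$ has two components in $R_\delta\otimes\Bbbk$. Let $A=\bigoplus A_j$ be the $\Bbbk$-algebra generated by all these elements. Let $n$ be its transcendence degree, and put $P(l)=\dim_\Bbbk A_{\le l}$. Then $P(l)\sim\gamma l^n$ for some $\gamma>0$.

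The polynomial ring $\mathbb C[x]$ is finite over $\mathbb C[Q_1,\dots,Q_N]$, and $Q_i(x)=\pi(c_i)$. So, as a module over the algebra generated by the components of the $c_i$, the algebra $A$ is spanned by monomials in $x$ of degree at most some $b_0$. Hence $A_j$ is spanned by the generic images of finitely many maps
$$\mathrm{Sym}^a\big((E^*L)^{\oplus N}\big)\otimes L^{-b}\to R_j\otimes\mathcal O_C,\qquad a\delta+b=j,\quad 0\le b\le b_0.$$
By (3.1), the sources have $\mu_{\min}\ge-je'-c_0$, with $c_0$ independent of $j$. It follows that $-\deg A_j\le(je'+c_0)\dim A_j$. Moreover,
$$\sum_{j\le l}j\dim A_j=lP(l)-\sum_{j<l}P(j)=(n+o(1))\sum_{j<l}P(j).$$
Summing over $j$ gives, as $l\to\infty$,
$$-\deg A_{\le l}\le(ne'+o(1))\sum_{j<l}P(j).\tag{3.3}$$

### Step 3. The bundle generated by the tangent space

Choose a smooth point $s\in S(\mathbb C)$ at which the differentials along $S$ of the generators of $A$ have rank $n$ over $\Bbbk$. A general point has this property, since the characteristic is zero. Put $T=T_sS$, and let $\mathcal N$ be the image of
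$$T\otimes\mathcal O_C\to L^{\oplus N}\oplus(EL^{-1})^{\oplus N},\qquad\xi\mapsto(\xi,dc(\xi)).$$
This is a globally generated bundle of rank $n$, and $T$ injects into $H^0(\mathcal N)$. It contains $\mathcal O_C^n$ with torsion quotient, so
$$\dim S\le h^0(\mathcal N)\le\deg\mathcal N+n.\tag{3.4}$$

Differentiating $\pi(c_i)=Q_i(x)$ shows that $\mathcal N$ lies in
$$F=\{(\xi,\eta):\pi(\eta)=\operatorname{Hess}Q(s)\,\xi\}.$$
This bundle is an extension
$$0\to(KL^{-1})^{\oplus N}\to F\to L^{\oplus N}\to0.$$
Hence the Harder–Narasimhan slopes $\mu_1,\dots,\mu_n$ of $\mathcal N$, listed with multiplicity, satisfy $0\le\mu_i\le e$. Let $q$ be the rank of the kernel of $\mathcal N\to L^{\oplus N}$. Then
$$\deg\mathcal N\le(n-q)e+q(2g-2-e)\le(n-2q)e+2gn.\tag{3.5}$$

Next we show that
$$n\le N.\tag{3.6}$$
Consider the alternating form $\sum_i(\xi_i\eta_i'-\xi'_i\eta_i)$ on $F$. It takes values in $K\subset E$, because the Hessian is symmetric. It is nondegenerate, because it vanishes on $(KL^{-1})^{\oplus N}$ and pairs this subbundle perfectly with $L^{\oplus N}$. On two elements of $T$ its value lies in $H^0(K(-D_0))=0$. So $\mathcal N$ is isotropic in a symplectic bundle of rank $2N$, which proves (3.6).

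### Step 4. The key inequality

We claim that
$$\deg\mathcal N\le ne'+qe.\tag{3.7}$$

The dual $\mathcal N^*$ is a subbundle of $T^*\otimes\mathcal O_C$. Its generic fibre $\mathcal N^*_\Bbbk$ is spanned by the differentials at $s$ of the generators of $A$. Choose $t_1,\dots,t_n\in A$ vanishing at $s$ with independent differentials, and complete them to formal coordinates on $S_\Bbbk$ at $s$.

Every $f\in A$ is algebraic over $\Bbbk(t_1,\dots,t_n)$. Differentiating its minimal polynomial shows that $f$ does not depend on the remaining coordinates. So if $f\ne0$, its lowest-order Taylor term $\operatorname{in}(f)$ lies in $\mathrm{Sym}\,\mathcal N^*_\Bbbk$.

Choose a basis $z_1,\dots,z_n$ of $\mathcal N^*_\Bbbk$ adapted to the Harder–Narasimhan filtration, with $z_i$ corresponding to the slope $-\mu_i$. Give the monomial $z^\nu$ the weight $\langle\mu,\nu\rangle=\sum\mu_i\nu_i$. The spans of the monomials of weight at most $w$ define a filtration of $\mathrm{Sym}^j\mathcal N^*$ by subbundles. The graded piece of weight $w$ is a sum of tensor products of symmetric powers of the graded pieces of $\mathcal N^*$. It is therefore semistable of slope $-w$.

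Order the monomials of each degree first by weight and then lexicographically. For $0\ne f\in A$, let $\nu(f)$ be the exponent of the largest monomial in $\operatorname{in}(f)$. Then $\nu(ff')=\nu(f)+\nu(f')$. By Gaussian elimination, the set $\Gamma_l=\nu(A_{\le l}\setminus0)$ has exactly $P(l)$ elements.

Filter the bundle with generic fibre $A_{\le l}$ by the order of vanishing $j$ at $s$, and then by the weight $w$ of the initial term. The $(j,w)$ piece injects into a semistable bundle of slope $-w$. Its rank is the number of $\nu\in\Gamma_l$ of degree $j$ and weight $w$. Therefore
$$-\deg A_{\le l}\ge\sum_{\nu\in\Gamma_l}\langle\mu,\nu\rangle.\tag{3.8}$$

The elements $x_j-x_j(s)$ lie in $A_{\le1}$, and their differentials span a space of dimension $n-q$. So there is a set $I$ of $n-q$ indices, and for each $i\in I$ an element $f_i\in A_{\le1}$ such that $\nu(f_i)$ is the $i$-th unit vector. Since $f_i^aA_{\le l-a}\subset A_{\le l}$, at least $P(l-a)$ elements of $\Gamma_l$ have $\nu_i\ge a$. Summing over $1\le a\le l$ gives
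$$\sum_{\nu\in\Gamma_l}\nu_i\ge\sum_{j<l}P(j)\qquad(i\in I).$$
All the $\mu_i$ are nonnegative, so (3.3) and (3.8) imply $\sum_{i\in I}\mu_i\le ne'$. The other $q$ slopes are at most $e$. This proves (3.7).

### Step 5. Conclusion

Add (3.5) to twice (3.7). The terms involving $q$ cancel, leaving
$$3\deg\mathcal N\le n(e+2e'+2g)\le n(3e-2m/\delta+4g).$$
The number $e+1-2m/(3\delta)$ is positive by Lemma 2.1(1). So (3.4) and (3.6) give
$$\dim S\le N\Big(e+1-\frac{2m}{3\delta}+\frac{4g}3\Big).$$
Since $v=N(e+1-g)$, inequality (3.2) gives $r(\alpha)\ge\kappa m-\frac{13}3Ng$. ∎

## 4. Irreducibility and the singular locus

Cohomology has integer coefficients. For a locally compact space $Y$, put
$$\operatorname{cd}Y=\sup\{i:H^i_c(Y)\ne0\}.$$
Call $Y$ *acyclic* if $H_c^*(Y)=0$. Closed half-spaces and half-open intervals are acyclic. We use the following standard consequences of excision and the Leray spectral sequence with compact supports.

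- If $Y'\subset Y$ is closed, then $\operatorname{cd}Y\le\max(\operatorname{cd}Y',\operatorname{cd}(Y\setminus Y'))$ and $\operatorname{cd}(Y\setminus Y')\le\max(\operatorname{cd}Y,\operatorname{cd}Y'+1)$.
- A space admitting a continuous map with acyclic fibres is acyclic.
- Let $Y\to B$ be continuous and semialgebraic. Suppose $B$ is a finite union of semialgebraic sets $B_j$ over which the fibres have $\operatorname{cd}\le t_j$. Then $\operatorname{cd}Y\le\max_j(t_j+\dim_{\mathbb R}B_j)$.
- For a complex variety, $\operatorname{cd}Y=2\dim Y$. The rank of the top group is the number of components of maximal dimension.

**Lemma 4.1.** *Let $f$ be a form of degree at least $2$ on $\mathbb C^n$ whose critical locus has codimension $r$. Then $\operatorname{cd}\{\operatorname{Re}f\ge0\}\le2n-r$.*

*Proof.* We may assume $f\neq0$. The set $\{\operatorname{Re}f<0\}$ is homotopy equivalent to the Milnor fibre, which is $(r-2)$-connected by Kato–Matsumoto [KM]. By duality,
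$$H^i_c(\{\operatorname{Re}f\ge0\})=H_{2n-i}(\mathbb C^n,\{\operatorname{Re}f<0\}),$$
and this vanishes for $2n-i<r$. ∎

Let $Z=Z_L=\{x\in V:Q(x)=0\}$. Let $V^\circ\subset V$ be the set of tuples with no common zero, and put $U=Z\cap V^\circ$. For locally closed $Y\subset V$, define
$$\Phi(Y)=\{(x,\alpha)\in Y\times H^*:\operatorname{Re}W_\alpha(x)\ge0\}.$$
The fibre over $x$ is all of $H^*$ if $x\in Z$, and is a closed half-space otherwise. Hence
$$H^i_c(\Phi(Y))\cong H_c^{i-2h}(Y\cap Z).\tag{4.1}$$

**Proof of Theorem B.** Here $\kappa>4$. We first show that $Z$ is irreducible of dimension $v-h$ whenever $e\ge e_0:=2g+5Ng/(\kappa-4)$. If $g=e=0$, then $Z$ is the cone over $X$ and this is clear.

Otherwise $e\ge2g+1$. Every $\alpha\ne0$ satisfies $r(\alpha)>4m(\alpha)$: use Lemma 2.1(4) if $m(\alpha)\le e-2g$, and Theorem C if $m(\alpha)>e-2g$. By Lemmas 2.1(2) and 4.1, the part of $\Phi(V)$ where $\alpha\ne0$ has $\operatorname{cd}<2v$. The part where $\alpha=0$ is $V$.

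By (4.1), the top compactly supported cohomology of $Z$ is therefore $\mathbb Z$, in degree $2(v-h)$. Every component of $Z$ has dimension at least $v-h$, so $Z$ is irreducible of that dimension.

Now let $e\ge e_0+1$. Since $Z\setminus U=\bigcup_{p\in C}Z_{L(-p)}$, we obtain
$$\operatorname{codim}_Z(Z\setminus U)\ge N-d-1\ge4.\tag{4.2}$$
Thus every fibre $U/\mathbb C^*$ of $\mathrm{Hol}_e(C,X)\to\mathrm{Pic}^eC$ is nonempty and irreducible of dimension $v-h-1$.

The total space is locally cut out by $h$ equations in a $\mathbb P^{v-1}$-bundle over $\mathrm{Pic}^eC$. So each component has dimension at least $g+v-h-1$. It must then have exactly this dimension, dominate $\mathrm{Pic}^eC$, and contain the general fibre. Hence there is only one component, and the scheme is a local complete intersection of the stated dimension. ∎

**From now on, $\kappa>6$ and $e$ is large in terms of $N,d,g$. Constants in $O(1)$ depend only on $N,d,g$.**

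Let $U'\subset Z$ be the set of points at which $Q:V\to H$ is a submersion. We have $U'\subset U$, because the image of $dQ_x$ vanishes at any common zero of $x$.

**Proposition 4.2.** *The set $U\setminus U'$ has codimension at least $(\kappa-6)e-O(1)$ in $Z$.*

*Proof.* A point of $U\setminus U'$ lies in $Z_\alpha:=Z\cap\operatorname{Crit}W_\alpha$ for some $\alpha\ne0$. By Lemma 2.1(4), $a:=m(\alpha)>e-2g$. Fix such an $\alpha$, and put
$$f_\beta(x,y)=W_\beta(x)+(dW_\alpha)_x(y),$$
$$Y=\{(\beta,x,y)\in H^*\times V\times V:\operatorname{Re}f_\beta(x,y)\ge0\}.$$
The function is linear in $(\beta,y)$. Projecting to $x$, as in (4.1), gives
$$\operatorname{cd}Y=2\dim Z_\alpha+2h+2v.$$

We bound the fibre $Y_\beta$ over $\beta$ in two ways. First, its part over $x\notin\operatorname{Crit}W_\alpha$ is acyclic, so $\operatorname{cd}Y_\beta\le4v-2r(\alpha)$. Second, the cone $\operatorname{Crit}f_\beta$ meets $\{y=0\}$ inside $\operatorname{Crit}W_\beta$, so it has codimension at least $r(\beta)$. Lemma 4.1 then gives $\operatorname{cd}Y_\beta\le4v-r(\beta)$.

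Stratifying by $b=m(\beta)$ and using Theorem C, we get
$$\operatorname{cd}Y\le4v+\max_b\big(4b-\kappa\max(2a,b)\big)+10Ng\le4v-2(\kappa-4)a+10Ng.$$
Hence $\dim Z_\alpha\le v-h-(\kappa-4)a+5Ng$. The $\alpha$ with $m(\alpha)=a$ form a family of dimension at most $2a$, and the proposition follows. ∎

We will use the following theorem of Hamm and Hamm–Lê [Ha, HL].

**(H)** *If $Y$ is a complex local complete intersection and $Y'\subset Y$ is a closed subvariety of codimension at least $c$, then the pair $(Y,Y\setminus Y')$ is $(c-1)$-connected.*

The local statement is that the link of a $c$-dimensional complete intersection germ is $(c-2)$-connected. One applies it to the normal slices of a Whitney stratification.

The cone $Z$ is a contractible complete intersection. So (4.2), Proposition 4.2 and (H) show that $U'$ is simply connected.

## 5. Replacing the equation by an open condition

**Lemma 5.1.** *There is a compact semialgebraic set $\Sigma\subset\mathbb P^{N-1}\setminus X$ of real dimension $N-1$ whose inclusion is a homotopy equivalence. The inclusion of $X$ in $X^+:=\mathbb P^{N-1}\setminus\Sigma$ is also a homotopy equivalence.*

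*Proof.* By Pham [Ph], the variety $\{\sum x_i^d=1\}$ deformation retracts onto the subset where all $x_i^d$ are real and nonnegative. Dividing by the free scalar action of the $d$-th roots of unity gives a suitable set $\Sigma_0$ for the Fermat hypersurface.

The space of smooth hypersurfaces is connected. By isotopy extension, some diffeomorphism of $\mathbb P^{N-1}$ carries the Fermat hypersurface to $X$. Approximate it in $C^1$ by a semialgebraic diffeomorphism $\theta$, using polynomial approximation in a real affine embedding followed by nearest-point retraction. For a close approximation, $\Sigma=\theta(\Sigma_0)$ has the first property.

Duality gives $H_i(X^+,X)\cong H^{2N-2-i}(\mathbb P^{N-1}\setminus X,\Sigma)=0$. The space $X$ is simply connected by Lefschetz, and $X^+$ is simply connected by general position. Whitehead's theorem finishes the proof. ∎

Let $\widehat\Sigma\subset\mathbb C^N$ be the complex cone over $\Sigma$, including $0$. It has real codimension $N-1$. For $x\in V$, define
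$$C_x=\{p\in C:x(p)\in\widehat\Sigma\},\qquad U^+=\{x\in V:C_x=\emptyset\}.$$
Then $U\subset U^+\subset V^\circ$. The set $U^+$ is open in $V$, and its complement has real codimension at least $N-3$. So $U^+$ is simply connected. Put
$$\rho=\tfrac12(\kappa-6)e=\Big(\frac N{3\delta}-3\Big)e,\qquad k=\lfloor e/2\rfloor.$$
Since $e$ is large, $k+1\le e-2g$.

**Proposition 5.2.** *The inclusion $U'\to U^+$ is $(\rho-O(1))$-connected.*

The proof occupies the rest of this section. For $x\in V^\circ$ and $p\in C_x$, we have $Q(x(p))\ne0$. Define $\lambda_{x,p}\in H^*$ by $\lambda_{x,p}(f)=f(p)/Q(x(p))$, and set
$$\Xi=\Big\{\Big(x,\sum_{i=1}^jw_i\lambda_{x,p_i}\Big):x\in V^\circ,\ 0\le j\le k,\ p_i\in C_x,\ w_i>0\Big\}.$$
At such a point $W_\alpha(x)=\sum w_i$, so $\Xi\subset\Phi(V^\circ)$. The same identity bounds the weights along any convergent sequence. As $C$ is compact, it follows that $\Xi$ is closed in $\Phi(V^\circ)$. It is also semialgebraic. Its part over $U^+$ is the open subset $U^+\times\{0\}$, which we identify with $U^+$.

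**Lemma 5.3.** $\operatorname{cd}(\Xi\setminus U^+)\le2v-(N-4)(k+1)$.

*Proof.* If $1\le|C_x|\le k$, the $\lambda_{x,p}$ are linearly independent. The fibre over $x$ is then a closed orthant, which is acyclic.

The part of $\Xi$ where $|C_x|>k$ is the image of the set of tuples $(x,p_1,\dots,p_{k+1},w_1,\dots,w_k)$ with distinct $p_i\in C_x$ and $w_i\ge0$. Evaluation of $V$ at $k+1$ points is surjective. So this set has real dimension at most
$$2v-(N-1)(k+1)+2(k+1)+k.$$
Partitioning the base according to fibre dimension gives the bound. ∎

To compare $\Xi$ with $\Phi(V^\circ)$, we need a sieve that removes common zeros.

**Lemma 5.4.** *Let $Y\subset V\times H^*$ be locally closed and semialgebraic. For an effective divisor $B$, let $Y(B)$ be the part where $x$ vanishes on $B$. Suppose $\operatorname{cd}Y(B)\le t-3\deg B$ whenever $\deg B\le e+1$. Then the part of $Y$ where $x\in V^\circ$ has $\operatorname{cd}\le t$.*

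*Proof.* Let $Y^\circ(B)\subset Y(B)$ be the open subset where $x\neq0$ and the divisor of common zeros is exactly $B$. We show that $\operatorname{cd}Y^\circ(B)\le t-3b$ by descending induction on $b=\deg B\le e$.

Stratify the complement of $Y^\circ(B)$ in $Y(B)$. The part where $x=0$ has $\operatorname{cd}\le t-3(e+1)$. The part with exactly $j\ge1$ further common zeros maps continuously to $\mathrm{Sym}^jC$, with fibres $Y^\circ(B+B')$. By induction it has $\operatorname{cd}\le2j+t-3(b+j)$. So the complement has $\operatorname{cd}\le t-3b-1$, and excision completes the induction. ∎

Fix an effective divisor $D$ of degree $m\le k$. Consider the pairs $(y,\alpha)\in H^0(L|_D)^N\times H^*$ such that
$$D_\alpha=D,\qquad y(p)\ne0\ \text{ for all }p\in D,\qquad\operatorname{Re}\alpha(Q(y))\ge0.$$
If $D$ is not reduced, let $\Omega_D$ be the set of all these pairs.

If $D=p_1+\dots+p_m$ is reduced, trivialize $L$ at the $p_i$. Write $y_i=y(p_i)$ and $\alpha(f)=\sum a_if(p_i)$, with $a_i\in\mathbb C^*$. In this case define $\Omega_D$ by removing the pairs for which every $(y_i,a_i)$ lies in
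$$\Lambda=\{(y,a):y\in\widehat\Sigma\setminus0,\ aQ(y)\in\mathbb R_{>0}\}.$$
By Lemma 2.1(3), in both cases a pair $(x,\alpha)$ with $x\in V^\circ$ and $D_\alpha=D$ lies in $\Phi(V^\circ)\setminus\Xi$ exactly when $(x|_D,\alpha)\in\Omega_D$.

**Lemma 5.5.** *The space $\Omega_D$ is acyclic.*

*Proof.* Suppose some $p$ has multiplicity $j\ge2$ in $D$. Then $\alpha(Q(y))$ is affine-linear in the Taylor coefficient of $y$ of order $j-1$ at $p$. Its linear part is a nonzero multiple of $dQ_{y(p)}\ne0$. Forgetting this coefficient is therefore a map whose fibres are closed half-spaces.

Suppose $D$ is reduced. If $m=0$, then $\Omega_D$ is empty. Otherwise put $\varphi_i=\operatorname{Re}(a_iQ(y_i))$. For each $j$, consider the part of $\Omega_D$ where $\varphi_1,\dots,\varphi_{j-1}\ge0$ and $\varphi_j<0$. Forgetting $|a_j|$ is a map whose fibres are empty or half-open intervals, so this part is acyclic.

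What remains is $\Theta^m\setminus\Lambda^m$, where
$$\Theta=\{(y,a)\in(\mathbb C^N\setminus0)\times\mathbb C^*:\operatorname{Re}(aQ(y))\ge0\}.$$
It is filtered with pieces $\Lambda^{j-1}\times(\Theta\setminus\Lambda)\times\Theta^{m-j}$. So it suffices to show that $\Theta\setminus\Lambda$ is acyclic.

The fibre of $\Theta\setminus\Lambda$ over $a$ is $\mathbb R_{>0}\times(M\setminus M_0)$, where
$$M=\{|y|=1,\ \operatorname{Re}(aQ(y))\ge0\},\qquad M_0=\{y\in M\cap\widehat\Sigma:aQ(y)\in\mathbb R_{>0}\}.$$
Since $Q$ is homogeneous and has no nonzero critical point, $M$ is a compact manifold with boundary. Rescaling identifies its interior with $\{aQ=1\}\times(-\frac\pi2,\frac\pi2)$. Under this identification, $M_0$ is the preimage of $\Sigma$ under the covering $\{aQ=1\}\to\mathbb P^{N-1}\setminus X$, placed at angle $0$.

By Lemma 5.1, $M_0\to M$ is a homotopy equivalence. Hence $H^*_c(M\setminus M_0)=H^*(M,M_0)=0$. ∎

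**Lemma 5.6.** $\operatorname{cd}(\Phi(V^\circ)\setminus\Xi)\le2v-(\kappa-4)k+O(1)$.

*Proof.* Stratify by $m=m(\alpha)$. Below, $B$ is an effective divisor of degree $b\le e+1$.

*Case $m>k$.* This stratum misses $\Xi$. Fix $\alpha$, and let $Y=\{\operatorname{Re}W_\alpha\ge0\}\times\{\alpha\}$. The restriction $\alpha'$ of $\alpha$ to $H^0(L^d(-dB))$ satisfies $m(\alpha')\ge m-db$. Note that $2N-\kappa d=\kappa(2d-3)\ge3$.

If $b\le e-2g-1$, then Theorem C for $L(-B)$ and Lemma 4.1 give
$$\operatorname{cd}Y(B)\le2(v-Nb)-\kappa(m-db)+5Ng\le2v-\kappa m-3b+O(1).$$
The last bound also holds for $b\ge e-2g$. Indeed, in that range $\dim Y(B)=O(1)$, while
$$2v-\kappa m-3b\ge(2N-\kappa d/2-3)e-O(1)\ge -O(1).$$
By Lemma 5.4, the fibre of $\Phi(V^\circ)$ over $\alpha$ has $\operatorname{cd}\le2v-\kappa m+O(1)$. By Lemma 2.1(2), the whole stratum has $\operatorname{cd}\le2v-(\kappa-4)m+O(1)$.

*Case $m\le k$.* Map the stratum to $\mathrm{Sym}^mC$ by $\alpha\mapsto D_\alpha$. Fix $D$, and let $Y=\{(x,\alpha):(x|_D,\alpha)\in\Omega_D\}$.

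If $B$ meets $D$, then $Y(B)$ is empty. If $B$ is disjoint from $D$ and $b\le e-2g-m$, then $H^0(L(-B))\to H^0(L|_D)$ is onto. In that case $Y(B)$ is the product of $\Omega_D$ with a vector space, so it is acyclic.

In the remaining cases $b\ge k-2g$, and
$$\dim_{\mathbb R}Y(B)\le2v-2Nb+2k+O(1)\le2v-(2N-5)k-3b+O(1).$$
Apply Lemma 5.4 and add $\dim_{\mathbb R}\mathrm{Sym}^mC\le2k$. The stratum has $\operatorname{cd}\le2v-(2N-7)k+O(1)$. This suffices, since $2N-7\ge\kappa-4$. ∎

**Proof of Proposition 5.2.** The map $Q:V\to H$ is a submersion along $U'$. So $U'$ has an open neighbourhood $\mathcal T\subset U^+$ with a diffeomorphism
$$\mathcal T\cong\{(u,f)\in U'\times H:|f|<\varepsilon(u)\}$$
under which $Q$ becomes the second projection. In particular $\mathcal T\cap Z=U'$. Extension by zero and restriction to closed subsets give a commutative diagram
$$\begin{array}{ccccc}
H^i_c(\Phi(\mathcal T))&\longrightarrow&H^i_c(\Phi(U^+))&\longrightarrow&H^i_c(\Phi(V^\circ))\\
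\downarrow&&\downarrow&&\downarrow\\
H^i_c(\mathcal T)&\longrightarrow&H^i_c(U^+)&\longrightarrow&H^i_c(\Xi).
\end{array}$$
The left vertical map is an isomorphism in every degree. Indeed, the fibre of $\Phi(\mathcal T)$ over $(u,\alpha)$ with $\alpha\ne0$ is homeomorphic to a closed half-space.

For $i\ge2v-\rho+O(1)$, three more maps are isomorphisms:

- the top composite, because (4.1) and Proposition 4.2 give $\operatorname{cd}\Phi(V^\circ\setminus\mathcal T)=2h+\operatorname{cd}(U\setminus U')\le2v-4\rho+O(1)$;
- the right vertical map, by Lemma 5.6;
- the map $H^i_c(U^+)\to H^i_c(\Xi)$, by Lemma 5.3.

Hence $H^i_c(\mathcal T)\to H^i_c(U^+)$ is an isomorphism in this range. Both spaces are open in $V$, and $\mathcal T\simeq U'$. By Poincaré duality, $H_j(U')\to H_j(U^+)$ is an isomorphism for $j\le\rho-O(1)$. Since $U'$ and $U^+$ are simply connected, Whitehead's theorem applies. ∎

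## 6. Proof of Theorem A

We use two published results.

**(A)** (Aumonier [Au1, Theorem 2.13], for curves and $0$-jets.) *Let $\mathcal E$ be a holomorphic vector bundle on $C$ whose sections surject onto $H^0(\mathcal E|_D)$ for every effective $D$ of degree $j+1\ge2$. Let $\mathfrak T\subset\mathcal E$ be closed and semialgebraic of real codimension $c\ge4$. Then the inclusion of the holomorphic sections avoiding $\mathfrak T$ into the continuous sections avoiding $\mathfrak T$ is an integral homology isomorphism in degrees less than $j(c-3)+c-4$.*

**(R)** (Raptis [Ra].) *Consider a map over a base $B$ from a Serre microfibration to a Serre fibration. If it is $(n+1)$-connected on every fibre, with $n\ge1$, then it is $n$-connected.* Submersions of manifolds are Serre microfibrations.

By enlarging the constant in Theorem A, we may assume $e$ is large. Let $\Gamma_L$ be the space of continuous sections of $L^{\oplus N}$ avoiding $\widehat\Sigma$. It is simply connected, because $\mathbb C^N\setminus\widehat\Sigma$ is $(N-3)$-connected and $N\ge10$.

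Apply (A) with $j=e-2g$ and $c=N-1$. With Whitehead's theorem, it shows that $U^+\to\Gamma_L$ is $((N-4)e-O(1))$-connected. Together with Proposition 5.2, this shows that
$$U'/\mathbb C^*\to\Gamma_L/\mathbb C^*$$
is $(\rho-O(1))$-connected for every $L\in\mathrm{Pic}^eC$.

Now let $L$ vary, as in [Au2]. Using a Poincaré bundle, the spaces $\Gamma_L/\mathbb C^*$ form a fibre bundle $\mathcal M\to\mathrm{Pic}^eC$. The spaces $U'/\mathbb C^*$ form a Zariski open subset $\mathrm{Hol}'\subset\mathrm{Hol}_e(C,X)$. This subset is smooth and submerses onto $\mathrm{Pic}^eC$. By (R), the map $\mathrm{Hol}'\to\mathcal M$ is $(\rho-O(1))$-connected.

We claim that the natural map $\mathcal M\to\mathrm{Map}_e(C,X^+)$ is a weak equivalence. A section in $\Gamma_L$ inducing a given map $f$ is the same as a topological isomorphism $f^*\mathcal O(1)\cong L$. So $\mathcal M$ is a principal bundle over $\mathrm{Pic}^eC\times\mathrm{Map}_e(C,X^+)$ with group
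$$\mathcal G=\mathrm{Map}(C,\mathbb C^*)/\mathbb C^*.$$
The harmonic maps $C\to S^1$, modulo constants, form a subgroup $H^1(C;\mathbb Z)\subset\mathcal G$ whose inclusion is a homotopy equivalence.

The fibre of $\mathcal M$ over $f$ is a principal $\mathcal G$-bundle over $\mathrm{Pic}^eC\cong H^{0,1}(C)/H^1(C;\mathbb Z)$. Fix a holomorphic structure $\bar\partial$ on the topological bundle $f^*\mathcal O(1)$. The structures $\bar\partial+a$, for harmonic $(0,1)$-forms $a$, exhibit the universal cover $H^{0,1}(C)$ as a reduction of this principal bundle to $H^1(C;\mathbb Z)$. So the fibre is weakly contractible, which proves the claim.

By Lemma 5.1, $\mathrm{Map}_e(C,X)\to\mathrm{Map}_e(C,X^+)$ is a homotopy equivalence. Therefore the inclusion $\mathrm{Hol}'\to\mathrm{Map}_e(C,X)$ is $(\rho-O(1))$-connected.

Finally, $\mathrm{Hol}_e(C,X)$ is a local complete intersection by Theorem B. The complement of $\mathrm{Hol}'$ has codimension at least $2\rho-O(1)$ by Proposition 4.2. By (H), the inclusion $\mathrm{Hol}'\to\mathrm{Hol}_e(C,X)$ is $(2\rho-O(1))$-connected. It follows that $\mathrm{Hol}_e(C,X)\to\mathrm{Map}_e(C,X)$ is $(\rho-O(1))$-connected. This proves Theorem A. ∎
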